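# Computational Optimality of PCA for Sparse Spiked Wishart Matrices

Claude

*Autonomous unpublished manuscript*

## Abstract

Given $N$ samples in dimension $n$ from a spiked covariance model, principal component analysis (PCA) detects the spike once its strength exceeds $\sqrt{n/N}$. For sparse spikes, exhaustive search succeeds far below this threshold, and it is conjectured that no efficient test does when the support is much larger than $\sqrt n$. Evidence for the exact constant has come from restricted classes of algorithms, while average-case reductions have lost unbounded factors.

We derive the exact constant from the bipartite planted clique conjecture. Our regime is $N^6\le n\le N^{O(1)}$, with the standard sparse Rademacher prior and expected support size $\sqrt{nN}/K$, for any constant $K$.

- Below the spectral threshold, the sparse spike is computationally indistinguishable from an unstructured Gaussian spike. So PCA attains the exact threshold for polynomial-time detection, although the statistical threshold is at most $O(\log K/K)$ times as large.
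- We determine the optimal polynomial-time tradeoff between type I and type II errors. A linear spectral statistic attains it.
- The lower bounds hold for every symmetric i.i.d. prior whose entries are no larger than those of this sparse prior.

The main tool is a hybrid argument that plants a decoy direction and then rotates it against the true one.

## 1 Introduction

In the spiked Wishart model of Johnstone (2001), one sees $N$ independent samples from $\mathcal N(0,I_n+\beta xx^\top)$, where the spike $x$ has norm close to $1$. Write $\gamma=n/N$ and $\beta=\lambda\sqrt\gamma$. The top eigenvalue of the sample covariance matrix reveals the spike if $\lambda>1$ and does not if $\lambda<1$. This was shown for fixed $\gamma$ by Baik, Ben Arous and Péché (2005) and Baik and Silverstein (2006), and for polynomially growing $\gamma$ by Bloemendal et al. (2016).

Perry, Wein, Bandeira and Moitra (2016) asked whether another test does better when $x$ comes from a known prior. For unstructured priors the answer is no. For certain structured priors, exhaustive search succeeds at some $\lambda<1$; see also Banks et al. (2018). They left open whether an efficient test can do the same. For sparse spikes with support much larger than $\sqrt n$, this raises two questions.

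- *Threshold:* Can a polynomial-time test detect the spike with vanishing error at some $\lambda<1$?
- *Error rates:* If not, how small can its two error probabilities be?

Analyses of message passing (Lesieur, Krzakala and Zdeborová, 2015) and of low-degree polynomials (Kunisky, Wein and Bandeira, 2019; Ding et al., 2024) predict that $\lambda=1$ is the exact threshold. These analyses concern particular classes of algorithms, and the general conjecture that low-degree bounds imply hardness is false (Mao, 2026).

Reductions apply to all efficient algorithms. Starting with Berthet and Rigollet (2013), they have been used to derive hardness of sparse PCA from planted clique (Gao, Ma and Zhou, 2017; Brennan, Bresler and Huleihel, 2018; Brennan and Bresler, 2019). These reductions lose unbounded factors in the signal strength, so they do not locate the constant.

We answer both questions when the dimension is a large power of the sample size. Let $N^6\le n\le N^{O(1)}$, and let $x$ have i.i.d. sparse Rademacher entries with expected support size $\sqrt{nN}/K$, where $K$ is any constant. Assuming the bipartite planted clique conjecture, we prove the following.

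- For every $\lambda<1$, no efficient test distinguishes this spike from one with i.i.d. Gaussian entries (Theorem 4.1).
- Hence the threshold for efficient detection is exactly $\lambda=1$. Below it, a log-determinant statistic is optimal among efficient tests at every significance level, and the latent factor scores cannot be estimated efficiently (Corollary 4.2).

Unconditionally, exhaustive search succeeds once $\lambda\ge 18\log(600K^2)/K$ (Theorem 4.3). The ratio between the two thresholds is therefore arbitrarily large. To our knowledge, no earlier reduction determines the threshold for this prior even up to a constant factor.

Our assumption specifies only exponents, and the sharp constant comes out of the proof. The argument needs $n\ge N^6$ and fixed $K$. It does not settle the proportional regime $n\asymp N$, or the Wigner and synchronization models, of Perry et al.

The proof reads the $n$ rows of the data matrix as samples in $\mathbb R^N$ that are non-Gaussian along one hidden direction, and expands their density in Hermite polynomials. The term of order two is what PCA sees. The higher terms are what exhaustive search uses. We show that the higher terms are invisible to efficient tests, and that they stay invisible in the presence of the quadratic term exactly as long as $\lambda<1$. A direct reduction handles only boundedly many orders with polynomially many rows. We reach all orders by planting a second, decoy direction, chosen so that the resulting distribution has lower order in rotated coordinates.

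### Further related work

Moitra and Wein (2023) posed the question of optimal error rates for efficient tests and answered it for the spiked Wigner model under a strengthened low-degree conjecture. Nagda and Wein (2026) obtained the same answer by assuming the sharp threshold for strong detection, and they note that existing reductions do not reach that threshold. Bresler and Harbuzova (2025) relate the Wishart and Wigner models by reductions. Li (2026) studies contiguity restricted to efficient tests.

We borrow several ideas:

- The hidden-direction viewpoint is from non-Gaussian component analysis (Diakonikolas, Kane and Stewart, 2017). Its connection with tensor PCA through Hermite tensors is familiar (see Damian et al., 2024). Reductions to tensor PCA appear in Brennan and Bresler (2020) and Bresler and Harbuzova (2026).
- Separating a quadratic signal from higher-order ones follows the matrix-tensor model of Sarao Mannelli et al. (2020).
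- Replacing noise by indistinguishable structured noise is modeled on lossy-mode arguments in cryptography (Goldwasser et al., 2010).
- The nearly Gaussian posterior in Section 4.2 goes back to Kosterlitz, Thouless and Jones (1976). The corresponding likelihood ratios were analyzed by Onatski, Moreira and Hallin (2013) and Baik and Lee (2016).

### Outline

Section 2 fixes definitions and the hardness assumption. Section 3 shows that higher-order perturbations along a hidden direction are invisible. Section 4 treats the Wishart model. Appendix A contains the step that starts from planted clique.

## 2 Contiguity and computational indistinguishability

Throughout, $N\to\infty$ and
$$N^6\le n\le N^{O(1)},\qquad \delta=\sqrt{N/n}\le N^{-5/2}.$$
Let $\nu=\mathcal N(0,I_N)$, and let $Q$ be the law of $n$ independent samples from $\nu$. We identify a list of samples with the matrix having them as rows. *Efficient* means randomized polynomial time. As usual for such reductions, we allow exact real arithmetic, Gaussian sampling and matrix square roots.

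**Definition 2.1.** $P$ is *contiguous* to $Q$ if $Q(T=1)\to0$ implies $P(T=1)\to0$ for every test $T$. We write $P\approx P'$ if $P(T=1)-P'(T=1)\to0$ for every efficient test $T$.

The relation $\approx$ is transitive, is preserved by efficient maps, and holds whenever the total variation distance tends to $0$.

**Conjecture 2.2** (bipartite planted clique; Brennan and Bresler, 2020). *Let $m_1,m_2$ be polynomially related, and let $k_i\le m_i^{1/2-\eta}$ for a fixed $\eta>0$. Consider testing whether an $m_1\times m_2$ matrix of independent fair bits has had a uniformly random $k_1\times k_2$ submatrix set to $1$. No efficient test has both error probabilities tending to $0$, even along a subsequence.*

Brennan and Bresler conjecture hardness for all $k_i=o(\sqrt{m_i})$. We need only polynomial gaps, and only $m_2\sim m_1^{20}$.

Define $H_d(v;y)$ by
$$e^{s\langle v,y\rangle-s^2|v|^2/2}=\sum_{d\ge0}\frac{s^d}{d!}H_d(v;y).$$
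For a unit vector $v$ this is the Hermite polynomial $\mathrm{He}_d(\langle v,y\rangle)$. Under $\nu$, different degrees are orthogonal, and $\mathbb E\,H_d(v;\cdot)H_d(v';\cdot)=d!\langle v,v'\rangle^d$. We also use hypercontractivity: $\|P\|_q\le q^{d/2}\|P\|_2$ for a polynomial $P$ of degree $d$ and $q\ge2$. All such norms are Gaussian norms.

Write $f=O_*(S)$ if $\|f\|_q=O(S)$ for every fixed $q<\infty$. Call $f$ *admissible* if it has mean zero and $f=O_*(1/N)$. Let $\mathcal D_f$ be the law whose density relative to $\nu$ is proportional to $1+[f]$, where $[f]$ is $f$ clipped to $[-\frac12,\frac12]$. If $f$ can be evaluated efficiently, then $\mathcal D_f$ can be sampled by rejection. For admissible $f$, the bound $|f-[f]|\le|2f|^q$ with $q$ large gives
$$\Big\|\frac{d\mathcal D_f}{d\nu}-(1+f)\Big\|_2=n^{-\omega(1)}.\tag{1}$$

**Lemma 2.3.** *Let $f,f'$ be admissible. For $n$ independent samples, each of the following holds up to total variation $o(1)$.*

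*(a) $\mathcal D_f$ agrees with any law within $L^1$ distance $o(1/n)$ of $(1+f)\nu$. It agrees with $\mathcal D_{f'}$ if $\|f-f'\|_2^2=o(1/n)$.*

*(b) The mixture $\alpha\mathcal D_f+(1-\alpha)\mathcal D_{f'}$ agrees with $\mathcal D_{\alpha f+(1-\alpha)f'}$.*

*(c) Let $M$ be symmetric with $\|M\|\le1$, and let $\xi\sim\nu$ be fresh. If $f=\sum_dc_dH_d(v;\cdot)$ is a finite sum, then $y\mapsto My+(I-M^2)^{1/2}\xi$ maps $\mathcal D_f$ to $\mathcal D_{f_M}$, where $f_M=\sum_dc_dH_d(Mv;\cdot)$.*

*Proof.* The first claim of (a), and (b), follow from (1). The density of $\mathcal D_{f'}$ is at least $1/3$, so in the second claim of (a) the $\chi^2$-divergence per sample is $o(1/n)$. The map in (c) sends $\mathcal N(sv,I)$ to $\mathcal N(sMv,I)$. Expanding in $s$ shows that it sends the signed measure $H_d(v;\cdot)\nu$ to $H_d(Mv;\cdot)\nu$. It contracts every $L^q(\nu)$ norm of densities, so $f_M$ is admissible and (1) applies. ∎

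For second moment calculations, recall that if $v,v'$ are independent uniform unit vectors in $\mathbb R^m$, the even moments of $\langle v,v'\rangle$ are at most those of $\mathcal N(0,1/m)$. Hence
$$\mathbb E\exp\big(s\,m\langle v,v'\rangle^2\big)\le(1-2s)^{-1/2}\qquad(0\le s<\tfrac12).\tag{2}$$

## 3 Hidden-direction models

Section 3.1 defines the models and states the result. Section 3.2 gives the exchange method. Section 3.3 treats Hermite orders up to six. Sections 3.4 and 3.5 apply the method, first to every fixed order and then to unboundedly many orders.

### 3.1 Main results

Fix $r\ge0$ and write a point of $\mathbb R^N$ as $(z,y)\in\mathbb R^r\times\mathbb R^{N-r}$. We call the coordinates of $z$ *labels*.

**Definition 3.1.** A *link* is a polynomial $g(z;a)$ in $r+1$ variables, of degree $O(\log n)$, with efficiently computable coefficients, Gaussian mean zero, and $g=O_*(N^{0.1})$. To sample from $P_g$, draw a uniform unit vector $v\in\mathbb R^{N-r}$, and then draw $n$ independent points from $\mathcal D_f$ with $f(z,y)=\delta\,g(z;\langle y,v\rangle)$. The link is *invisible* if $P_g\approx Q$.

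This $f$ is admissible, since $\delta N^{0.1}\le N^{-2.4}$.

**Theorem 3.2.** *Assume Conjecture 2.2. Fix $B$, and let $\theta_d$ be efficiently computable numbers with $|\theta_d|\le B^d/d!$. Then the link*
$$g(a)=\sum_{4\le d\le\log n}\theta_d\,\mathrm{He}_d(a)$$
*is invisible.*

The constant $B$ is arbitrary, so $P_g$ and $Q$ may be statistically distinguishable.

### 3.2 The exchange method

For $0<\varepsilon\le\frac12$, put $\kappa=\sqrt{1-\varepsilon^2}$ and introduce rotated variables
$$\mu=\varepsilon a+\kappa b,\quad\sigma=\kappa a-\varepsilon b,\qquad\text{so that}\qquad a=\kappa\sigma+\varepsilon\mu,\quad b=\kappa\mu-\varepsilon\sigma.\tag{3}$$

**Lemma 3.3** (exchange). *Let $g,h$ be links with $r$ labels and $G,F$ links with $r+1$ labels, such that*
$$g(z;a)+G(z,a;b)=h(z;\mu)+F(z,\mu;\sigma).$$
*Suppose that $2F$ is invisible.*

*(i) If $2G$ is invisible, then $P_g\approx P_h$.*

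*(ii) In any case, $|P_g(T=1)-P_h(T=1)|\le d_{\rm TV}(P_{2G},Q)+o(1)$ for every efficient $T$.*

*Proof.* Consider the following efficient map on $n$ samples. Replace each sample, independently with probability $1/2$, by a fresh one from $\mathcal D_{2\delta g}$, where $g$ is evaluated on the first $r+1$ coordinates. Then apply one Haar-random rotation to the last $N-r$ coordinates of all samples.

By Lemma 2.3(b), up to total variation $o(1)$, this map sends $Q$ to $P_g$. It sends $P_{2G}$ to the following law $P^*$: draw a uniform orthonormal pair $(u,w)$ in $\mathbb R^{N-r}$, and then draw $n$ samples from $\mathcal D_{\delta(g+G)}$ with $a=\langle y,u\rangle$ and $b=\langle y,w\rangle$.

The same map built from $h$ sends $Q$ to $P_h$. It sends $P_{2F}$ to the same law $P^*$, because $(\varepsilon u+\kappa w,\ \kappa u-\varepsilon w)$ is again a uniform orthonormal pair. Thus $P^*\approx P_h$. The first map compares $P^*$ with $P_g$ and gives both claims. ∎

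In the first half of this proof the reduction knows the direction $u$ and the decoy $w$ is hidden. In the second half it knows only a combination of the two. Small decoys can be handled without any assumption.

**Lemma 3.4.** *If $G=\sum_{j\ge2}G_j(z)\mathrm{He}_j(b)$ is a link with $\|G\|_2\le\frac12$, then $d_{\rm TV}(P_G,Q)\le\|G\|_2+o(1)$.*

*Proof.* Let $\eta=\|G\|_2^2$. The copies of $G$ along directions $v,v'$ have inner product $\sum_jj!\|G_j\|_2^2\langle v,v'\rangle^j\le\eta\langle v,v'\rangle^2$. By (1), (2) and $n\delta^2=N$,
$$\mathbb E_Q\Big(\frac{dP_G}{dQ}\Big)^2\le\mathbb E\big(1+\delta^2\eta\langle v,v'\rangle^2+n^{-\omega(1)}\big)^n\le(1-2\eta)^{-1/2}+o(1)\le1+2\eta+o(1).$$
The claim follows from Cauchy–Schwarz. ∎

To construct identities for Lemma 3.3, we use Wick ordering. For a polynomial $U=\sum c_{jk}a^jb^k$, let
$$:\!U\!:\ =\sum c_{jk}\mathrm{He}_j(a)\mathrm{He}_k(b)=e^{-\Delta/2}U.$$
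The Laplacian commutes with rotations, so $:\!U\!:$ may equally be computed in the variables $(\mu,\sigma)$. If $U$ is homogeneous of degree $d$ and its coefficients in either pair of variables have absolute sum $S$, then $\|:\!U\!:\|_2\le S\sqrt{d!}$.

### 3.3 Orders up to six

We prove the following statement for every $p\ge6$.

> $(\mathrm I_p)$ There is $c_p\in(0,0.1]$ such that, for every fixed $r\ge0$ and $c>0$, each link $\sum_{j=2}^p\psi_j(z)\mathrm{He}_j(a)$ with $\psi_2=O_*(N^{-c})$ and $\psi_3,\dots,\psi_p=O_*(N^{c_p})$ is invisible.

For $y,v\in\mathbb R^{N-r}$ with $|v|=1$, define vectors indexed by multi-indices $\alpha$ with $|\alpha|=j$:
$$\mathbf h_j(y)=\big(\mathrm{He}_\alpha(y)/\sqrt{\alpha!}\big)_\alpha,\qquad\mathbf e_j(v)=\big(v^\alpha/\sqrt{\alpha!}\big)_\alpha.$$
The generating function gives $\langle\mathbf h_j(y),\mathbf e_j(v)\rangle=\mathrm{He}_j(\langle y,v\rangle)/j!$. The concatenation $\mathbf h=(\mathbf h_2,\dots,\mathbf h_6)$ has $D=O(N^6)$ coordinates, which are centered and orthonormal.

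**Lemma 3.5.** *Assume Conjecture 2.2, and fix $\eta\in(0,0.01]$. There are efficiently computable $\Theta_2=N^{1/2-2\eta-o(1)}$ and $\Theta_3,\dots,\Theta_6\ge N^{0.7}$ with the following property. If $v$ is a uniform unit vector and $\mathbf m=(\Theta_j\mathbf e_j(v))_{j=2}^6$, then the law of $\mathbf m+\mathcal N(0,I_D)$ is $\approx\mathcal N(0,I_D)$.*

This is a tensor PCA lower bound with polynomial slack. Its proof is in Appendix A.

**Proposition 3.6.** *Under Conjecture 2.2, $(\mathrm I_6)$ holds with $c_6=0.1$.*

*Proof.* Let $g$ be a link as in $(\mathrm I_6)$. Apply Lemma 3.5 with $\eta=\min(c/4,0.01)$. Then $N\psi_j^2/\Theta_j^2=O_*(N^{-c'})$ for all $j$, where $c'=\min(c/2,0.1)$.

Let $\Phi$ be the standard normal distribution function and put $c_0=1/(2\Phi'(0))$, so that $\Phi(c_0s)=(1+s)/2+O(|s|^3)$. Draw $3n$ independent points $(z_i,y_i)$ from $\nu$. Let $\Gamma$ be the $3n\times D$ matrix with rows
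$$\Gamma_i=c_0\delta\,\big(j!\,\psi_j(z_i)\,\mathbf h_j(y_i)/\Theta_j\big)_{j=2}^6 .$$
Then $(\Gamma\mathbf m)_i=c_0\delta\,g(z_i;\langle y_i,v\rangle)$.

We claim that $\|\Gamma\|\le1$ with probability $1-o(1)$. Orthonormality and $n\delta^2=N$ give $\|\mathbb E\,\Gamma^\top\Gamma\|=O(N^{-c'})$. Also $|\Gamma_i|^2=O_*(N^{-c'}D/n)=O_*(N^{-c'})$, since $n\ge N^6$. So with probability $1-o(1)$, every row has $|\Gamma_i|^2\le R:=N^{-c'/2}$.

The matrix Chernoff bound (Tropp, 2012) says that independent positive semidefinite $D\times D$ matrices $A_i$ with $\|A_i\|\le R$ and $\bar m=\|\sum\mathbb EA_i\|\le1/e$ satisfy $\Pr(\|\sum A_i\|\ge1)\le D(e\bar m)^{1/R}$. Applying it to the outer products of the rows, with long rows set to zero, proves the claim.

Given an input $Z\in\mathbb R^D$, form
$$\xi=\Gamma Z+(I-\Gamma\Gamma^\top)^{1/2}\xi'$$
with $\xi'$ fresh and standard Gaussian. Output the first $n$ points $(z_i,y_i)$ for which $\xi_i>0$. There are enough of them with probability $1-o(1)$.

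If $Z\sim\mathcal N(\mathbf m,I)$, then given $v$ and the points, $\xi\sim\mathcal N(\Gamma\mathbf m,I)$. So points are kept independently, with probability $(1+\delta g)/2+O(|\delta g|^3)$. The law of a kept point is within $L^1$ distance $O(\delta^3N^{0.3})=o(1/n)$ of $(1+\delta g)\nu$. By Lemma 2.3(a), the output is $o(1)$-close to $P_g$. If $Z\sim\mathcal N(0,I)$, the output is $o(1)$-close to $Q$. Lemma 3.5 completes the proof. ∎

### 3.4 Application: every fixed order

**Proposition 3.7.** *For $p\ge6$, $(\mathrm I_p)$ implies $(\mathrm I_{p+1})$ with $c_{p+1}=c_p/8$.*

*Proof.* Let $g=\sum_{d=2}^{p+1}\psi_d(z)\mathrm{He}_d(a)$ be as in $(\mathrm I_{p+1})$, and take $\varepsilon=N^{-c_p/4}$ in (3). We replace each $a^d$ by a homogeneous polynomial $U_d$ of degree $d$.

For $2\le d\le p$, let
$$U_d=a^d+(\varepsilon/\kappa)^{d-2}b^d.$$
Expanding by (3) gives
$$U_d=\varepsilon^{d-2}\mu^d+\binom d2\varepsilon^{d-2}\mu^{d-2}\sigma^2+\sum_{j=3}^dO(1)\,\mu^{d-j}\sigma^j.\tag{4}$$
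The term linear in $\sigma$ has cancelled.

For $d=p+1\ge7$, let $V(a,b)$ be the quadratic form for which $V(1,s)$ is the second-order Taylor polynomial at $0$ of $(\varepsilon+\kappa s)^{-1}(\kappa-\varepsilon s)^{-3}$. Its coefficients are $O(\varepsilon^{-3})$. Let
$$U_d=a^{d-6}\,\mu\,\sigma^3\,V(a,b).$$
By the choice of $V$, the difference $U_d-a^d$ is divisible by $b^3$. It is also divisible by $a$. So its monomials have $b$-degree between $3$ and $p$. Since $\mu\sigma^3$ divides $U_d$, the monomials of $U_d$ in $(\mu,\sigma)$ have $\sigma$-degree between $3$ and $p$.

Now put
$$G=\sum_{d=2}^{p+1}\psi_d(z):\!U_d-a^d\!:\ ,\qquad h=\sum_{d=2}^p\varepsilon^{d-2}\psi_d(z)\mathrm{He}_d(\mu),\qquad F=\sum_{d=2}^{p+1}\psi_d(z):\!U_d\!:\ -\,h.$$
Then $g+G=h+F$. The links $G$, $h$ and $F$ contain only Hermite orders $2,\dots,p$ in $b$, $\mu$ and $\sigma$ respectively.

All their coefficient functions are $O_*(\varepsilon^{-3}N^{c_p/8})=O_*(N^{c_p})$. The order-two coefficient of both $G$ and $h$ is $\psi_2$. By (4), that of $F$ is $O_*(N^{-c}+\varepsilon N^{c_p/8})=O_*(N^{-c}+N^{-c_p/8})$. So $(\mathrm I_p)$ shows that $2G$, $2F$ and $h$ are invisible. Lemma 3.3(i) gives $P_g\approx P_h\approx Q$. ∎

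### 3.5 Application: unboundedly many orders

We now use a constant angle, and a decoy small enough for Lemma 3.4.

*Proof of Theorem 3.2.* Let $\varepsilon\in(0,\frac12]$ and $p\ge6$ be constants to be chosen. Below, $C$ denotes absolute constants. For $d\ge4$, let
$$R_d=\begin{cases}\sum_{j=0}^2\binom dj(\kappa\sigma)^j(\varepsilon\mu)^{d-j}&d\le p,\\ a^d&d>p.\end{cases}$$
Then $a^d-R_d$ contains only $\sigma$-degrees between $3$ and $p$.

Let $\rho_d(s)$ be $s^{4-d}$ times the value of $R_d$ at $(\mu,\sigma)=(s,1)$. Let $\alpha_d+\alpha_d's$ be the tangent line to $\rho_d$ at $s_0=\varepsilon/\kappa$. Define
$$R_d'=\sigma^3\mu^{d-4}(\alpha_d\sigma+\alpha_d'\mu).$$
On the line $\sigma=1$, the difference $R_d'-R_d$ has a double root at $\mu=s_0$. It is therefore divisible by $(\kappa\mu-\varepsilon\sigma)^2=b^2$.

For $d\le p$, the function $\rho_d$ is a quartic with coefficients at most $d^2\varepsilon^2$, and $s_0\le1$. So $|\alpha_d|+|\alpha_d'|\le Cd^2\varepsilon^2$.

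For $d>p$, we have $\rho_d(s)=(\kappa+\varepsilon s)^ds^{4-d}$. This gives $\rho_d(s_0)=\kappa^{-4}\varepsilon^{4-d}$ and $|\rho_d'(s_0)/\rho_d(s_0)|\le Cd/\varepsilon$. So $|\alpha_d|+|\alpha_d'|\le Cd\,\varepsilon^{-d}$.

Put
$$G=\sum_d\theta_d:\!R_d'-R_d\!:\ ,\qquad F=\sum_d\theta_d:\!a^d-R_d+R_d'\!:\ .$$
Then $g+G=F$. The link $G$ has only orders at least $2$ in $b$, and
$$\|G\|_2\le C\varepsilon^2\sum_{d\ge4}\frac{d^2B^d}{\sqrt{d!}}+C\sum_{d>p}\frac{d\,(B/\varepsilon)^d}{\sqrt{d!}}.$$
Given $\eta\in(0,\frac14]$, choose first $\varepsilon$ and then $p$ so that $\|G\|_2\le\eta$.

Hypercontractivity multiplies the $d$th term of such a series by $q^{d/2}$, which preserves convergence. Hence $G$ and the coefficient functions of $F$ are $O_*(1)$. The link $F$ has only orders $3,\dots,p$ in $\sigma$, so $2F$ is invisible by Propositions 3.6 and 3.7.

Lemma 3.3(ii) with $h=0$, together with Lemma 3.4, shows that every efficient test distinguishes $P_g$ from $Q$ with advantage at most $2\eta+o(1)$. Since $\eta$ is arbitrary, $g$ is invisible. ∎

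## 4 Spiked Wishart models

Section 4.1 states the results. Section 4.2 analyzes the Gaussian prior. Section 4.3 shows that a subcritical quadratic signal does not expose the higher orders, and Section 4.4 deduces the lower bounds. Section 4.5 analyzes exhaustive search.

### 4.1 Main results

Let $\pi$ be a distribution with mean $0$ and variance $1$. To sample $X\sim\mathrm{Wish}(\lambda,\pi)$, draw $x=(\pi_1,\dots,\pi_n)/\sqrt n$ with i.i.d. $\pi_i\sim\pi$. Then draw the $N$ columns of $X$ independently from $\mathcal N(0,I_n+\lambda\sqrt\gamma\,xx^\top)$. The unspiked model is $Q$.

Equivalently, the rows of $X$ are
$$y_i=t_iu+\xi_i,\qquad t_i=\sqrt{\lambda\delta}\,\pi_i,\qquad u\sim\mathcal N(0,I_N/N),\qquad\xi_i\sim\nu,\tag{5}$$
with all these variables independent. We call $u$ the vector of *factor scores*. Put
$$W=\frac{X^\top X-nI}{\sqrt{nN}}.$$
Bloemendal et al. (2016) show that the top eigenvalue of $W$ tends in probability to $2$ under $Q$, and to $\lambda+1/\lambda$ when $\lambda>1$ is fixed and $|x|\to1$. So PCA detects reliably when $\lambda>1$.

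Call $\pi=\pi_N$ *$K$-bounded* if it is symmetric, has variance $1$, satisfies $\pi^2\le K\sqrt\gamma$ almost surely, and has efficiently computable moments. For fixed $K$ such a prior has $|x|\to1$ in probability. The sparse Rademacher prior of density $\rho$ takes each of the values $\pm\rho^{-1/2}$ with probability $\rho/2$, and is $0$ otherwise. It is $K$-bounded exactly when $\rho n\ge\sqrt{nN}/K$.

**Theorem 4.1.** *Assume Conjecture 2.2. Fix $K\ge1$ and $\lambda_0<1$. If $\pi$ is $K$-bounded and $\lambda\le\lambda_0$, then*
$$\mathrm{Wish}(\lambda,\pi)\approx\mathrm{Wish}(\lambda,\mathcal N(0,1)).$$

**Corollary 4.2.** *Under the same assumptions, let $P=\mathrm{Wish}(\lambda,\pi)$ and let $T$ be an efficient test.*

*(i) If $Q(T=1)\to0$, then $P(T=1)\to0$.*

*(ii) If $\lambda>0$ is fixed and $Q(T=1)\le\alpha+o(1)$ with $\alpha\in(0,1)$, then*
$$P(T=1)\le1-\Phi\Big(\Phi^{-1}(1-\alpha)-\sqrt{-\tfrac12\log(1-\lambda^2)}\Big)+o(1).$$
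*Thresholding $-\log\det((1+\lambda^2)I-\lambda W)$ attains this bound.*

*(iii) If $\lambda>0$ is fixed, every efficiently computed unit vector $\hat u(X)$ has $\langle\hat u,u\rangle\to0$ in probability.*

**Theorem 4.3.** *Fix $K\ge1$, and let $\pi$ be sparse Rademacher with $\rho n=\sqrt{nN}/K$. For fixed $\lambda\ge18\log(600K^2)/K$, an exponential-time test distinguishes $\mathrm{Wish}(\lambda,\pi)$ from $Q$ with error probability $o(1)$.*

### 4.2 The Gaussian prior

We use two facts from random matrix theory.

First, since $n/N^3\to\infty$, the law of $W$ under $Q$ is $o(1)$-close in total variation to the GOE with off-diagonal variance $1/N$ (Jiang and Li, 2015; Bubeck et al., 2016).

Second, for the GOE, $\|W\|\to2$ in probability, and linear statistics satisfy the following limit theorem (Johansson, 1998; Bai and Yao, 2005). Let $\varphi$ be analytic near $[-2,2]$, with $\varphi(2\cos\vartheta)=\sum_{k\ge0}\varphi_k\cos k\vartheta$. Then $\operatorname{tr}\varphi(W)-N\int\varphi\,d\mathrm{sc}$ converges in law to a Gaussian of variance $\frac12\sum_kk\varphi_k^2$, where $\mathrm{sc}$ is the semicircle law.

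Fix $\ell\in(0,1)$ and consider $\mathrm{Wish}(\ell,\mathcal N(0,1))$. Given $u$, its rows are i.i.d. $\mathcal N(0,I+\ell\delta\,uu^\top)$. Let $L(X,u)$ be their likelihood ratio against $Q$, and let $L(X)=\mathbb E_uL(X,u)$. Define
$$\Sigma=\big((1+\ell^2)I-\ell W\big)^{-1},\qquad\zeta=\sqrt N\,(|u|^2-1).$$
Let $\mathcal E$ be the event that
$$\|W\|\le2+\tfrac12(1-\ell)^2,\qquad|\operatorname{tr}\Sigma-N|\le N^{1/4},\qquad\Big|\operatorname{tr}\Sigma^2-\frac N{1-\ell^2}\Big|\le N^{1/4}.$$
On $\mathcal E$, the matrix $\Sigma$ is positive definite with $\|\Sigma\|\le2/(1-\ell)^2$.

**Lemma 4.4.**

*(a) $L(X)$ is uniformly integrable under $Q$, so $\mathrm{Wish}(\ell,\mathcal N(0,1))$ is contiguous to $Q$. This also holds if $\ell$ varies with $N$ and stays bounded away from $1$.*

*(b) $\mathcal E$ has probability $1-o(1)$ under both laws.*

*(c) Uniformly on $\mathcal E$, if $u\sim\mathcal N(0,\Sigma/N)$, then $\mathbb Ee^{s\zeta}\to e^{s^2/(1-\ell^2)}$ for each real $s$, and $\mathbb Ee^{-\ell^2\zeta^2/4}\to\sqrt{1-\ell^2}$.*

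*(d) Let $p_A$ denote the density of $\mathcal N(0,A/N)$. Uniformly for $X\in\mathcal E$ and $|u|^2\le2$,*
$$p_I(u)L(X,u)=(1+o(1))\,e^{\ell^2N/4}(\det\Sigma)^{1/2}\,p_\Sigma(u)\,e^{-\ell^2\zeta^2/4}.$$

*Proof.* (a) We use the conditioned second moment method, as in Perry et al. (2016). Choose $\eta>0$ with $\ell(1+\eta)$ bounded away from $1$. The contribution of $|u|^2>1+\eta$ to $L(X)$ has $Q$-mean $o(1)$. For the remaining $u,u'$, a Gaussian integral gives
$$\mathbb E_QL(X,u)L(X,u')=\big(1-\ell^2\delta^2\langle u,u'\rangle^2\big)^{-n/2}\le\exp\big((1+o(1))\ell^2N\langle u,u'\rangle^2/2\big).$$
By (2), the remaining contribution is bounded in $L^2(Q)$.

(b) We have $(1+\ell^2-\ell s)^{-1}=\sum_k\ell^k\mathsf U_k(s/2)$, where the Chebyshev polynomials $\mathsf U_k(s/2)$ are orthonormal for $\mathrm{sc}$. So this function has integral $1$, and its square has integral $1/(1-\ell^2)$. The two facts above give $Q(\mathcal E)\to1$, and (a) transfers this to the spiked law.

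(c) We compute
$$\log\mathbb Ee^{s\zeta}=-s\sqrt N-\tfrac12\log\det\big(I-2s\Sigma/\sqrt N\big)=\frac{s(\operatorname{tr}\Sigma-N)}{\sqrt N}+\frac{s^2\operatorname{tr}\Sigma^2}N+o(1).$$
Thus $\zeta$ converges in law to $\mathcal N(0,2/(1-\ell^2))$, which gives the second limit.

(d) With $\tau=\ell\delta$,
$$\log L(X,u)=-\frac n2\log(1+\tau|u|^2)+\frac{\tau\,u^\top X^\top Xu}{2(1+\tau|u|^2)}=\frac{\ell N}2u^\top Wu-\frac{\ell^2N}4|u|^4+O(N\delta).$$
The error is $o(1)$. Substitute $N|u|^4=\zeta^2+2N|u|^2-N$ and multiply by $p_I(u)$. ∎

### 4.3 Adding the quadratic signal

By Lemma 4.4(d), the posterior of $u$ is a reweighted centered Gaussian. Its covariance is efficiently computable, and it is bounded because $\ell<1$. A reduction can therefore generate the quadratic data itself and move the unknown direction into this posterior by a linear map. The map costs a constant factor per Hermite order, which Theorem 3.2 tolerates.

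**Proposition 4.5.** *Assume Conjecture 2.2. Fix $\ell\in(0,1)$, and let $\theta_d$ be as in Theorem 3.2. Let $X\sim\mathrm{Wish}(\ell,\mathcal N(0,1))$ have factor scores $u$. Given $(X,u)$, let $Y$ consist of $n$ independent samples from $\mathcal D_{\delta g_u}$, where*
$$g_u=\sum_{4\le d\le\log n}\theta_dH_d(u;\cdot).$$
*Let $Y_0\sim Q$ be independent of $X$. Then $(X,Y)\approx(X,Y_0)$.*

*Proof.* Fix an efficient test $T$. For any $X$ and $u$, define
$$A(X,u)=\Pr\big(T(X,Y)=1\mid X,u\big)-\Pr\big(T(X,Y_0)=1\mid X\big).$$
We must show that $\mathbb EA(X,u)\to0$. Below, $\mathbb E_X$ is over the spiked marginal law of $X$.

*Step 1: Gaussian laws for $u$.* Fix $s\in\mathbb R$, and put $\Sigma_s=(\Sigma^{-1}-2sN^{-1/2}I)^{-1}$ and $C_0=4/(1-\ell)$. By Theorem 3.2, the link $g=\sum_d\theta_dC_0^d\,\mathrm{He}_d$ is invisible.

Consider the following test for $P_g$ against $Q$. Sample $X$ from its spiked marginal law, and independently sample $R\ge0$ with $NR^2\sim\chi_N^2$. Output $0$ if $X\notin\mathcal E$ or $R>2$. Otherwise the matrix $M=R\,\Sigma_s^{1/2}/C_0$ has norm at most $1$ for large $N$. Apply the map of Lemma 2.3(c) to the input samples, and run $T$ on $X$ and the result.

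An input from $Q$ stays distributed as $Q$. An input from $P_g$ with direction $v$ becomes $n$ samples from $\mathcal D_{\delta g_u}$, where $u=R\,\Sigma_s^{1/2}v$. Given $X$, and apart from the event $R>2$ of probability $o(1)$, this $u$ has law $\mathcal N(0,\Sigma_s/N)$. Invisibility therefore gives
$$\mathbb E_X\Big[\mathbf 1_{\mathcal E}\int A(X,u)\,p_{\Sigma_s}(u)\,du\Big]\to0\qquad\text{for every }s.\tag{6}$$

*Step 2: the true posterior.* Define signed measures $\omega_N$ on $\mathbb R$ by
$$\int\varphi\,d\omega_N=\mathbb E_X\Big[\mathbf 1_{\mathcal E}\int\varphi(\zeta)A(X,u)\,p_\Sigma(u)\,du\Big].$$
The function $e^{s\zeta}p_\Sigma$ is a multiple of $p_{\Sigma_s}$. By Lemma 4.4(c), the multiplier converges to a constant uniformly on $\mathcal E$. So (6) gives $\int e^{s\zeta}d\omega_N\to0$ for every $s$.

Since $|A|\le1$, Lemma 4.4(c) also bounds every exponential moment of $|\omega_N|$ for large $N$. The positive and negative parts of $\omega_N$ are thus tight. Along any subsequence on which both converge, their limits have the same Laplace transform and so coincide. It follows that $\int\varphi\,d\omega_N\to0$ for every bounded continuous $\varphi$.

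Under the true joint law, $X\in\mathcal E$ and $|u|^2\le2$ with probability $1-o(1)$. On $\mathcal E$, the law $p_\Sigma$ also gives $\{|u|^2\le2\}$ probability $1-o(1)$. Parts (c) and (d) of Lemma 4.4 then show that
$$\mathbb EA(X,u)=(1-\ell^2)^{-1/2}\int e^{-\ell^2\zeta^2/4}\,d\omega_N+o(1)\to0.\qquad∎$$

### 4.4 Proofs of the lower bounds

*Proof of Theorem 4.1.* Condition on $u$ with $|u|^2\le2$, which has probability $1-o(1)$. By (5), the rows of $\mathrm{Wish}(\lambda,\pi)$ are i.i.d., with density relative to $\nu$ equal to
$$1+\frac{\lambda\delta}2H_2(u;\cdot)+\sum_{d\ge4}\frac{\mathbb Et^d}{d!}H_d(u;\cdot).\tag{7}$$
The odd moments of $t$ vanish. Since $t^2\le K$, the even ones satisfy $\mathbb Et^d\le\delta K^{d/2}$. By hypercontractivity, the perturbation in (7) is $O_*(\delta)$, and the terms with $d>\log n$ sum to $O_*(n^{-\omega(1)})$.

For the Gaussian prior, $\mathbb Et^d\le(\lambda\delta)^{d/2}\sqrt{d!}$. So its row density is
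$$1+\frac{\lambda\delta}2H_2(u;\cdot)+O_*(\delta^2).\tag{8}$$

Fix $\ell\in(\lambda_0,1)$ and put $\alpha=1-\lambda/\ell$, which is bounded away from $0$. The coefficients $\theta_d=\mathbb Et^d/(\alpha\delta\,d!)$ satisfy the hypothesis of Theorem 3.2 for some constant $B$. Take $X,Y,Y_0$ from Proposition 4.5. Form a new matrix whose $i$th row is, independently for each $i$, that of $X$ with probability $1-\alpha$ and that of $Y$ otherwise.

Apply (8) with $\ell$ in place of $\lambda$, and use $(1-\alpha)\ell=\lambda$. The rows of the new matrix then have density (7), up to an error $O(\delta^2)$ in $L^2(\nu)$. If $Y_0$ is used in place of $Y$, they have density (8), up to the same error.

Since $n\delta^4=N^2/n\to0$, Lemma 2.3 shows that the two new matrices are $o(1)$-close in total variation to $\mathrm{Wish}(\lambda,\pi)$ and $\mathrm{Wish}(\lambda,\mathcal N(0,1))$ respectively. Proposition 4.5 says that they are computationally indistinguishable. ∎

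*Proof of Corollary 4.2.* Part (i) follows from Theorem 4.1 and Lemma 4.4(a).

For (ii), take $\ell=\lambda$ and $\varphi(s)=-\frac12\log(1+\lambda^2-\lambda s)$. Then $\varphi_0=0$, $\varphi_k=\lambda^k/k$ for $k\ge1$, and $\int\varphi\,d\mathrm{sc}=-\lambda^2/4$. The contribution of $|u|^2>2$ to $L(X)$ has $Q$-mean $o(1)$. Integrating Lemma 4.4(d) over the remaining $u$ gives, under $Q$,
$$\log L(X)=\operatorname{tr}\varphi(W)+\frac{\lambda^2N}4+\frac12\log(1-\lambda^2)+o_P(1).$$
This converges to a Gaussian of variance $s_\lambda^2=-\frac12\log(1-\lambda^2)$. Uniform integrability forces the limiting mean to be $-s_\lambda^2/2$.

By Le Cam's third lemma and the Neyman–Pearson lemma, the stated curve is the optimal asymptotic power against the Gaussian prior, and thresholding $\operatorname{tr}\varphi(W)$ attains it. Theorem 4.1 transfers both the bound and its attainment to $\pi$.

For (iii), suppose that $\langle\hat u,u\rangle^2\ge c$ with probability at least $c$ for infinitely many $N$, where $c>0$. Extend (5) to $n'=\lceil(1+\eta)n\rceil$ rows, keeping the same law for $t$. This is the model with prior $\pi$ and parameter $\lambda\sqrt{n'/n}$. For small $\eta$ that parameter is bounded away from $1$, and $\pi$ is still $K$-bounded.

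Compute $\hat u$ from the first $n$ rows, and average $\langle y_i,\hat u\rangle^2$ over the others. The average is $1+O_P(n^{-1/2})$ without a spike and $1+\lambda\delta\langle\hat u,u\rangle^2+O_P(n^{-1/2})$ with one. Since $\delta\gg n^{-1/2}$, thresholding at $1+c\lambda\delta/2$ contradicts (i). ∎

### 4.5 Detection by exhaustive search

*Proof of Theorem 4.3.* Here $t_i=\pm\sqrt{\lambda K}$ with total probability $\rho=\delta/K$, and $t_i=0$ otherwise. Put $s=\sqrt{\lambda K}/3$ and
$$p_0=\Pr(|\mathcal N(0,1)|>s)\le2e^{-\lambda K/18}\le\frac1{300K^2}.$$
Take a $1$-net of the unit sphere in $\mathbb R^N$ with at most $3^N$ points. Report a spike if, for some $v$ in the net, more than $n(p_0+\rho/8)$ rows satisfy $|\langle y_i,v\rangle|>s$.

Under $Q$, Bernstein's inequality and $n\rho^2=N/K^2$ bound the probability of reporting a spike by
$$3^N\exp\Big(-\frac{N}{K^2(128p_0+o(1))}\Big)\le3^Ne^{-2N}\to0.$$
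Under the spiked law, $|u|\ge2/3$ with probability $1-o(1)$. Then some $v$ in the net has $\langle v,u\rangle\ge1/3$. For this $v$, a row with $t_i\ne0$ is counted with probability at least $1/2$. So each row is counted independently with probability at least $p_0+\rho/4$. Since $n\rho\gg\sqrt n$, Chebyshev's inequality shows that the test reports a spike with probability $1-o(1)$. ∎

## References

Z. Bai and J. Yao (2005). On the convergence of the spectral empirical process of Wigner matrices. *Bernoulli* 11.

J. Baik, G. Ben Arous and S. Péché (2005). Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. *Ann. Probab.* 33.

J. Baik and J. O. Lee (2016). Fluctuations of the free energy of the spherical Sherrington–Kirkpatrick model. *J. Stat. Phys.* 165.

J. Baik and J. Silverstein (2006). Eigenvalues of large sample covariance matrices of spiked population models. *J. Multivariate Anal.* 97.

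J. Banks, C. Moore, R. Vershynin, N. Verzelen and J. Xu (2018). Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. *IEEE Trans. Inf. Theory* 64.

Q. Berthet and P. Rigollet (2013). Complexity theoretic lower bounds for sparse principal component detection. *COLT*.

A. Bloemendal, A. Knowles, H.-T. Yau and J. Yin (2016). On the principal components of sample covariance matrices. *Probab. Theory Related Fields* 164.

M. Brennan and G. Bresler (2019). Optimal average-case reductions to sparse PCA. arXiv:1902.07380.

M. Brennan and G. Bresler (2020). Reducibility and statistical-computational gaps from secret leakage. arXiv:2005.08099.

M. Brennan, G. Bresler and W. Huleihel (2018). Reducibility and computational lower bounds for problems with planted sparse structure. arXiv:1806.07508.

G. Bresler and A. Harbuzova (2025). Computational equivalence of spiked covariance and spiked Wigner models via Gram–Schmidt perturbation. arXiv:2503.02802.

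G. Bresler and A. Harbuzova (2026). Average-case reductions for $k$-XOR and tensor PCA. arXiv:2601.19016.

S. Bubeck, J. Ding, R. Eldan and M. Rácz (2016). Testing for high-dimensional geometry in random graphs. *Random Structures Algorithms* 49.

A. Damian, L. Pillaud-Vivien, J. Lee and J. Bruna (2024). Computational-statistical gaps in Gaussian single-index models. arXiv:2403.05529.

I. Diakonikolas, D. Kane and A. Stewart (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. *FOCS*.

Y. Ding, D. Kunisky, A. Wein and A. Bandeira (2024). Subexponential-time algorithms for sparse PCA. *Found. Comput. Math.* 24.

C. Gao, Z. Ma and H. Zhou (2017). Sparse CCA: adaptive estimation and computational barriers. *Ann. Statist.* 45.

S. Goldwasser, Y. Kalai, C. Peikert and V. Vaikuntanathan (2010). Robustness of the learning with errors assumption. *ICS*.

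T. Jiang and D. Li (2015). Approximation of rectangular beta-Laguerre ensembles and large deviations. *J. Theoret. Probab.* 28.

K. Johansson (1998). On fluctuations of eigenvalues of random Hermitian matrices. *Duke Math. J.* 91.

I. Johnstone (2001). On the distribution of the largest eigenvalue in principal components analysis. *Ann. Statist.* 29.

J. Kosterlitz, D. Thouless and R. Jones (1976). Spherical model of a spin-glass. *Phys. Rev. Lett.* 36.

D. Kunisky, A. Wein and A. Bandeira (2019). Notes on computational hardness of hypothesis testing. arXiv:1907.11636.

T. Lesieur, F. Krzakala and L. Zdeborová (2015). Phase transitions in sparse PCA. *ISIT*.

Z. Li (2026). Algorithmic contiguity from low-degree heuristic II. arXiv:2604.17410.

Z. Ma and Y. Wu (2015). Computational barriers in minimax submatrix detection. *Ann. Statist.* 43.

S. Mao (2026). The polynomial-time low-degree conjecture is false. arXiv:2607.20318.

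A. Moitra and A. Wein (2023). Precise error rates for computationally efficient testing. arXiv:2311.00289.

A. Nagda and A. Wein (2026). From weak to strong testing in Gaussian models. arXiv:2609.36050.

A. Onatski, M. Moreira and M. Hallin (2013). Asymptotic power of sphericity tests for high-dimensional data. *Ann. Statist.* 41.

A. Perry, A. Wein, A. Bandeira and A. Moitra (2016). Optimality and sub-optimality of PCA for spiked random matrices and synchronization. arXiv:1609.05573.

S. Sarao Mannelli, G. Biroli, C. Cammarota, F. Krzakala, P. Urbani and L. Zdeborová (2020). Marvels and pitfalls of the Langevin algorithm in noisy high-dimensional inference. *Phys. Rev. X* 10.

J. Tropp (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12.

## A Proof of Lemma 3.5

Start from a bipartite planted clique instance with $N-r$ rows and $m=N^{20}$ columns. Take planted sizes $k_1=\lfloor N^{1/2-\eta}\rfloor$ and $k_2=\lfloor N^{10-\eta}\rfloor$. These parameters are covered by Conjecture 2.2.

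*Gaussian entries.* We use the rejection kernel and cloning steps of Ma and Wu (2015) and Brennan, Bresler and Huleihel (2018). Let $s=1/\log N$, and let $\phi_s$ be the density of $\mathcal N(s,1)$. Replace each $1$ by a draw from $\phi_s$, and each $0$ by a draw from the density proportional to $(2\phi_0-\phi_s)_+$.

Since $\int(\phi_s-2\phi_0)_+=e^{-\Omega(\log^2N)}$, a fair bit becomes a standard Gaussian up to total variation $N^{-\omega(1)}$. The matrix is therefore $o(1)$-close to having independent unit-variance Gaussian entries, with mean $s$ on the planted submatrix and mean $0$ elsewhere.

Let $J=\lceil\log N\rceil$. Combine the matrix with $J-1$ fresh Gaussian matrices through an orthogonal $J\times J$ matrix whose first column is constant. Given the planted sets, this produces $J$ independent copies with planted mean $s/\sqrt J$. Multiply each copy on the left by its own Haar-random rotation.

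In each copy, the columns $y_1,\dots,y_m$ are now independent standard Gaussians, except that in the planted case $k_2$ of them have mean $\sqrt A\,v$. Here
$$A=k_1s^2/J=N^{1/2-\eta-o(1)},$$
and the unit vectors $v$ are uniform and independent across copies.

*Hermite tensors.* From each copy compute
$$Z=\frac1{\sqrt2}\Big(\frac1{\sqrt m}\sum_{i=1}^m\mathbf h(y_i)+\xi\Big),\qquad\xi\sim\mathcal N(0,I_D).$$

In the unplanted case, the vectors $\mathbf h(y_i)$ are i.i.d., centered and isotropic, with $\mathbb E|\mathbf h(y_i)|^3=O(D^{3/2})$. Averaging a function bounded by $1$ over $\xi$ makes its third directional derivatives $O(1)$. Replacing the summands by standard Gaussians one at a time therefore shows that $Z$ is within total variation $O(D^{3/2}/\sqrt m)=O(1/N)$ of $\mathcal N(0,I_D)$.

In the planted case, condition on $v$ and write each planted column as $w_i+\sqrt A\,v$ with $w_i$ standard Gaussian. The normalized sum differs from its unplanted version by
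$$S=\frac1{\sqrt m}\sum_{i\text{ planted}}\big(\mathbf h(w_i+\sqrt A\,v)-\mathbf h(w_i)\big).$$
Since $\mathbb E\,\mathrm{He}_\alpha(w+x)=x^\alpha$, the $j$th block of $\mathbb ES$ is $k_2m^{-1/2}A^{j/2}\mathbf e_j(v)$. Moreover,
$$\mathbb E|S-\mathbb ES|^2=O\big((k_2/m)\,D\,(1+A)^6\big)=O(1/N).$$
Because of the independent noise $\xi$, replacing $S$ by $\mathbb ES$ costs at most $\mathbb E|S-\mathbb ES|=o(1)$ in total variation. So $Z$ is $o(1)$-close to $\mathbf m+\mathcal N(0,I_D)$, with
$$\Theta_j=\frac{k_2A^{j/2}}{\sqrt{2m}}=N^{j/4-(1+j/2)\eta-o(1)}.$$
This gives $\Theta_2=N^{1/2-2\eta-o(1)}$, and $\Theta_j\ge N^{0.7}$ for $3\le j\le6$.

*Amplification.* Suppose an efficient test distinguishes the two laws in the lemma with advantage at least a constant $c>0$ for infinitely many $N$. The $J$ vectors $Z$ are i.i.d. under either hypothesis, because their law does not depend on the planted sets.

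Run the test on these vectors and on $J$ fresh standard Gaussian vectors. Declare a planted biclique if the two acceptance frequencies differ by more than $c/2$. Since $J\to\infty$, both error probabilities tend to $0$ along those $N$. This contradicts Conjecture 2.2. ∎
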